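\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\bR{{\mathbb R}}\def\bC{{\mathbb C}}\def\bQ{{\mathbb Q}}\def\bK{{\mathbb K}}
\def\vol{\operatorname{vol}}\def\covol{\operatorname{covol}}
\def\im{\operatorname{im}}\def\Alt{\operatorname{Alt}}\def\tr{\operatorname{tr}}
\def\cR{{\mathcal R}}\def\cC{{\mathcal C}}
\newcommand{\sect}[1]{\vskip5mm\begin{center}{\bf #1}\end{center}\vskip1mm}
\newcommand{\para}[1]{\vskip2mm\noindent{\bf #1}}
\newcommand{\pf}{\vskip1mm\noindent{\it Proof.} }
\newcommand{\rf}[1]{\vskip1mm\noindent[#1]}
\begin{document}
\title[Noncocompact lattices of small covolume]{Finiteness of noncocompact lattices with bounded Euler-Poincar\'e characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\sect{1. Introduction}

\para{1.1.} A lattice in a semisimple Lie group is a discrete subgroup $\Gamma$ of finite covolume. Its orbifold Euler-Poincar\'e characteristic $\chi(\Gamma)$ is proportional to the covolume, and geometric questions often single out the lattices for which it is small. The fundamental groups of fake projective planes, with $\chi=3$, are an example. They are arithmetic, and this allowed Prasad and Yeung [PY] to classify them by means of the volume formula of [P]. Noncocompact arithmetic subgroups of ${\rm SU}(2,1)$ are treated in the same way in [PY, 3.6].

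The general principle behind such classifications is the finiteness theorem of Borel and Prasad [BP]. It gives only finitely many {\it arithmetic} lattices with $\chi$ nonzero and bounded, even when the ambient group varies. Arithmeticity is a real hypothesis here. The group ${\rm PO}(n,1)$ contains noncocompact nonarithmetic lattices for every $n\geqslant2$ ([GP]), and they are not classified. In this paper we remove the hypothesis for noncocompact lattices.

\para{1.2. Theorem.} {\it Let $c>0$. Up to isomorphism, there are only finitely many pairs $(G,\Gamma)$, where $G\neq{\rm PSL}_2(\bR)$ is a connected simple Lie group with trivial center, and $\Gamma$ is a noncocompact lattice in $G$ with $0<|\chi(\Gamma)|\leqslant c$.}
\vskip1mm

The Hecke triangle groups show that ${\rm PSL}_2(\bR)$ must be excluded.

\para{1.3.} Let $X$ be real or complex hyperbolic $n$-space, and let $X_u$ be its compact dual, which is $S^n$ or ${\bf P}^n_{\bC}$. For a lattice $\Gamma$ acting on $X$, put
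$$\nu(\Gamma)=\vol(\Gamma\backslash X)/\vol(X_u).$$
By the Gauss-Bonnet theorem, $|\chi(\Gamma)|=\chi(X_u)\nu(\Gamma)$. We will deduce Theorem 1.2 from the following bounds, in which $\Gamma$ may be nonarithmetic and may have torsion.

\para{1.4. Theorem.} {\it For all sufficiently large $n$:}

(i) {\it every noncocompact lattice $\Gamma$ in ${\rm PO}(n,1)$ satisfies $\nu(\Gamma)\geqslant2^{0.19n}$;}

(ii) {\it every noncocompact lattice $\Gamma$ in ${\rm PU}(n,1)$ satisfies $\nu(\Gamma)\geqslant n^{0.9n}$.}
\vskip1mm

Applying (i) to the normalizer of a lattice gives an analogue of the bound of Hurwitz. A noncompact real hyperbolic manifold $M$ of finite volume and large even dimension $n$ has at most $2^{-0.19n}|\chi(M)|$ isometries.

\para{1.5.} The smallest noncocompact arithmetic lattices in these groups were determined by Belolipetsky [Be], Belolipetsky and Emery [BE], and Emery and Stover [ES]. Without arithmeticity, the smallest noncompact real hyperbolic orbifolds are known for $n\leqslant9$; see Hild [H]. The published lower bounds known to us which hold for all $n$ and allow torsion, such as those of Adeboye and Wei [AW] and of Parker [Pa], tend to zero with $n$. For complex hyperbolic manifolds with unipotent cusp groups, strong bounds are due to Bakker and Tsimerman [BT].

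\para{1.6.} Here is the plan of the proof. In \S3 we estimate the volume of one cusp. We follow Adams [Ad] and Kellerhals [K] in the real case, and Hersonsky and Paulin [HP] and Parker [Pa] in the complex case. The use of spherical codes to bound hyperbolic packings comes from Cohn and Zhao [CZ]. These estimates have the order of the point group $F$ of the cusp in the denominator. This order can exceed $n!$, and then the estimates give nothing. The rest of the paper overcomes this loss.

In \S4 we show that a large $F$ has one of two properties. It may have a flag of fixed subspaces with many small steps, which forces the lattice of the cusp to be so sparse that the loss is recovered. Otherwise $F$ has a subgroup which yields an element of $\Gamma$ whose fixed set $Y\subset X$ has bounded codimension. This section uses the classification of finite simple groups. Its methods are close to those of Weisfeiler [We] and Collins [Co] for linear groups, and of Kempe, Pyber and Shalev [KPS] and Babai [Ba] for permutation groups.

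In \S5 we prove that at least half of such a $Y$ carries an embedded tube of radius independent of $n$. Passing from $Y$ to $X$ therefore multiplies the covolume by an exponential factor, and \S6 concludes by induction on $n$.

\para{1.7.} The method needs a cusp, and we prove nothing about cocompact lattices. Our bounds are also much smaller than the growth $\exp(cn^2\log n)$ known for arithmetic lattices, and we have not computed the dimension from which they hold.

\sect{2. Preliminaries}

\para{2.1.} Let $\bK$ be $\bR$ or $\bC$. Equip $V=\bK^{n+1}$ with a hermitian form of signature $(n,1)$. Let $U(V)$ be its isometry group, and $G_n$ the quotient of $U(V)$ by the scalars. The space $X$ of negative lines is given curvature $-1$ if $\bK=\bR$, and holomorphic curvature $-4$ if $\bK=\bC$. Let $\omega_k$ be the volume of the unit ball in $\bR^k$. Then
$$\vol(S^n)=2\pi\omega_{n-1},\qquad \vol({\bf P}^n_\bC)=\pi^n/n!,\qquad (4/k)^{k/2}\leqslant\omega_k\leqslant(2\pi e/k)^{k/2}.$$
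By Minkowski's lemma on reduction modulo $3$, a finite subgroup of ${\rm GL}_k(\bQ)$ has order at most $3^{k^2}$.

\para{2.2.} By the {\it rank} of a linear automorphism $\gamma$ we mean $\dim\im(\gamma-1)$.

For $x\in X$, changing the sign of the form on the line $x$ gives a positive definite form on $V$. We denote the corresponding operator norm by $\|\cdot\|_x$. It satisfies $\|a\|_y\leqslant e^{2d(x,y)}\|a\|_x$.

Let $\gamma,\gamma'\in U(V)$ have rank at most $k$, where $2k\leqslant n$. Choose a subspace $W$ of dimension $2k+1$ containing $x$, $\im(\gamma-1)$ and $\im(\gamma'-1)$. It has signature $(2k,1)$, and both elements preserve $W$ and act trivially on $W^\perp$. Thus {\it a pair of elements of bounded rank can be studied, together with the norm $\|\cdot\|_x$, in a Lie group which does not depend on $n$.}

\para{2.3.} In what follows, $\Gamma$ is a noncocompact lattice in $G_n$. We use the standard description of its cusps ([GR]). Place a parabolic fixed point of $\Gamma$ at $\infty$, and let $\Gamma_\infty$ be its stabilizer.

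If $\bK=\bR$, then $\Gamma_\infty$ is a crystallographic group of $\bR^N$, where $N=n-1$. In this case we put $\overline\Gamma_\infty=\Gamma_\infty$.

If $\bK=\bC$, then $\Gamma_\infty$ contains a lattice of the Heisenberg group with finite index. Its vertical translations form an infinite cyclic central subgroup. The quotient $\overline\Gamma_\infty$ by this subgroup is a crystallographic group of $\bC^{n-1}=\bR^N$, where $N=2n-2$.

In both cases, $\Lambda$ denotes the lattice of translations of $\overline\Gamma_\infty$, and $F=\overline\Gamma_\infty/\Lambda$ is the {\it point group}. It acts faithfully on the $N$-dimensional $\bQ$-vector space $\Lambda\otimes\bQ$.

\para{2.4. Lemma.} {\it Let $Y$ be the hyperbolic space of a hermitian space $V_Y$, and let $m=\dim_\bR Y$. Let $\Delta$ be a group acting properly discontinuously on $Y$ by projective isometries of $V_Y$. Let $I$ be a countable $\Delta$-set in which every stabilizer $\Delta_i$ preserves a proper nonzero subspace of $V_Y$. Let $(A_i)_{i\in I}$ and $(A'_i)_{i\in I}$ be equivariant families of Borel subsets of $Y$, such that $A'_i$ contains the closed ball of radius $t$ about each point of $A_i$. Then}
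$$\int_{\Delta\backslash Y}\#\{i\,|\,y\in A_i\}\,dy\ \leqslant\ (\cosh t)^{1-m}\int_{\Delta\backslash Y}\#\{i\,|\,y\in A'_i\}\,dy.$$

\pf By unfolding, it suffices to show that
$$\vol(\Delta_i\backslash A'_i)\geqslant(\cosh t)^{m-1}\vol(\Delta_i\backslash A_i)$$
for each $i$. Let $U$ be a proper nonzero subspace preserved by $\Delta_i$. Either $U\cap U^\perp$ is a null line, or one of $U$, $U^\perp$ contains a negative vector. So $\Delta_i$ preserves a set $Z$ which is either a point at infinity or a proper totally geodesic $\bK$-subspace of $Y$.

Move each point of $Y-Z$ a distance $t$ directly away from $Z$. This map is injective, commutes with $\Delta_i$, and sends $A_i-Z$ into $A'_i$. If $Z$ is at infinity, its Jacobian is at least $e^{(m-1)t}$. Otherwise the volume density at distance $\rho$ from $Z$ is $\cosh^a\rho\,\sinh^b\rho$, where $a\geqslant\dim_\bR Z$, $b\geqslant0$ and $a+b\geqslant m-1$. When $\rho$ increases by $t$, each of $\cosh\rho$ and $\sinh\rho$ is multiplied by at least $\cosh t$. \hfill$\square$

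\sect{3. The volume of a cusp}

\para{3.1.} Let $E$ be a $\bQ$-vector space of dimension $N$, and $F$ a finite subgroup of ${\rm GL}(E)$. Consider the flags
$$E=E_0\supsetneq E_1\supsetneq\cdots\supsetneq E_\ell,\qquad E_i=E_{i-1}\cap\ker(g_i-1),\quad g_i\in F,$$
and put $u_i=\dim E_{i-1}/E_i$. We define $\eta(F)$ to be the maximum of $\sum u_i\log(N/u_i)$ over all such flags. Clearly $0\leqslant\eta(F)\leqslant N\log N$.

\para{3.2. Proposition.} {\it Let $\bK=\bR$, and let $F$ be the point group of a cusp of $\Gamma$. If $n$ is sufficiently large, then}
\begin{equation}
\nu(\Gamma)\geqslant2^{0.195n}/|F|\qquad\text{\it and}\qquad\nu(\Gamma)\geqslant9^{-N}e^{\eta(F)/2}/|F|.
\end{equation}

\pf Take the largest horoball at $\infty$ whose distinct $\Gamma$-translates have disjoint interiors. Normalize the upper half-space so that it is $\{z\geqslant1\}$. One of its translates is a Euclidean ball of diameter $1$, based at some point $p\in\bR^N$. Distinct points of $\Gamma_\infty p$ are then at distance at least $1$. In particular, nonzero vectors of $\Lambda$ have length at least $1$. Put $A=\covol(\Lambda)/|F|$, so that the cusp has volume $A/N$.

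Suppose that two horoballs are at signed distances $a$ and $b$ from a point $x$, and that their centers are seen from $x$ at an angle $\theta$. The signed distance between them is $a+b+\log\sin^2(\theta/2)$. Hence $\theta\geqslant\pi/3$ if they have disjoint interiors and $a,b\leqslant\log2$.

Now enlarge all our horoballs by $\log2$. By the preceding remark, no point lies in more than $\tau_n$ of the enlarged ones, where $\tau_n$ is the kissing number of $\bR^n$. Integration over $\Gamma\backslash X$ gives
$$2^NA/N\leqslant\tau_n\vol(\Gamma\backslash X).$$
The enlarged horoballs based at the points of $\Gamma_\infty p$ meet $\{z=1\}$ in unit balls, and the stabilizer of $p$ in $\Gamma_\infty$ embeds in $F$. Integration over $\Gamma_\infty\backslash\{z=1\}$ therefore gives $\omega_N/|F|\leqslant\tau_nA$. Thus
$$\nu(\Gamma)\geqslant\frac{2^N}{2\pi N\tau_n^2|F|}.$$
By Kabatiansky and Levenshtein [KL], $\tau_n\leqslant2^{0.402n}$ for large $n$. This proves the first bound.

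For the second, take a flag in $E=\Lambda\otimes\bQ$ realizing $\eta(F)$, and put $\Lambda_i=\Lambda\cap E_i$. If $\lambda\in\Lambda_{i-1}-\Lambda_i$, then
$$1\leqslant|(g_i-1)\lambda|\leqslant2\,{\rm dist}(\lambda,E_i\otimes\bR).$$
So the projection of $\Lambda_{i-1}$ orthogonally to $E_i$ is a lattice of rank $u_i$ whose nonzero vectors have length at least $1/2$. Its covolume is at least $4^{-u_i}\omega_{u_i}\geqslant(4u_i)^{-u_i/2}$. Similarly, $\Lambda_\ell$ has covolume at least $(4N)^{-\dim E_\ell/2}$. Multiplying these bounds, we get
$$\covol(\Lambda)\geqslant(4N)^{-N/2}e^{\eta(F)/2}.$$
The second bound follows, since $\nu(\Gamma)\geqslant A/(2\pi N\omega_N)$ and $\sqrt{8\pi e}<9$. \hfill$\square$
\vskip2mm

The complex counterpart is essentially contained in [HP] and [Pa].

\para{3.3. Proposition.} {\it If $\bK=\bC$, then}
\begin{equation}
\nu(\Gamma)\geqslant\frac{(n-1)!}{(4\pi)^n|F|}.
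\end{equation}

\pf Realize $X$ as the set of $(z,w)\in\bC^{n-1}\times\bC$ with $u:={\rm Im}\,w-|z|^2>0$. With $s={\rm Re}\,w$, the volume element is $\frac14u^{-n-1}dz\,ds\,du$. After a dilation, we may assume that $w\mapsto w+1$ generates the vertical translations in $\Gamma$.

The commutator of Heisenberg translations lying over $a,b\in\Lambda$ is the vertical translation by $\pm4\,{\rm Im}\langle a,b\rangle$. This nondegenerate alternating form is therefore integral on $\Lambda$, so $\covol(\Lambda)\geqslant4^{1-n}$.

For $\gamma\in\Gamma-\Gamma_\infty$, the vertical translations at $\infty$ and at $\gamma\infty$ preserve the complex geodesic joining these points. Shimizu's lemma in that geodesic shows that $\{u>1\}$ is disjoint from its image under $\gamma$. Hence $\vol(\Gamma\backslash X)\geqslant4^{-n}/(n|F|)$. \hfill$\square$

\sect{4. Finite linear groups of large order}

In this section, $E$ is a $\bQ$-vector space of dimension $N$, and $F$ is any finite subgroup of ${\rm GL}(E)$.

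\para{4.1. Proposition.} {\it Given $\varepsilon,B>0$, there are $r$ and $N_0$ such that for $N\geqslant N_0$, at least one of the following holds.}

(a) $|F|\leqslant e^{\varepsilon N}$.

(b) $\eta(F)\geqslant B\log|F|$.

(c) {\it $F$ contains an element $h$ of prime order $p$ and rank at most $r$, and an element $a$ of order prime to $p$, such that $a$ normalizes but does not centralize $\langle h\rangle$, and $\im(a-1)\subset\im(h-1)$.}
\vskip1mm

We first reduce to a permutation group of degree $O(N)$.

\para{4.2. Lemma.} {\it Given $\varepsilon>0$, there is a constant $C$, independent of $N$ and $F$, with the following property. Some subgroup $F_1$ of index at most $e^{\varepsilon N}$ in $F$ permutes the summands of a decomposition $E=\bigoplus U_b$, and preserves a spanning set $\Omega\subset\bigcup(U_b-\{0\})$ which has at most $C$ elements in each $U_b$.}

\pf Choose a decomposition of $E$ permuted by $F$ with as many nonzero summands as possible. Let $U$ be a summand, $d$ its dimension, and $P$ the group induced on $U$ by its stabilizer. Then $P$ permutes no nontrivial decomposition of $U$, so every normal subgroup of $P$ acts isotypically on $U$. We claim that {\it $U$ has an unordered basis whose $P$-orbit has $e^{o(d)}$ elements}, uniformly as $d\to\infty$.

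An abelian normal subgroup of $P$ is cyclic, and its order $k$ satisfies $\varphi(k)\leqslant d$. By P.~Hall's theorem ([As, 23.9]), each Sylow subgroup of the Fitting subgroup of $P$ is therefore a central product of two groups. The first is trivial or extraspecial, and the second is cyclic or, for the prime $2$, has a cyclic subgroup of index $2$. The product of the faithful degrees of the extraspecial factors is at most $d$. It follows that the Fitting subgroup has order $d^{O(1)}$.

The product of the components of $P$ has a faithful irreducible complex representation of degree at most $d$. This is a tensor product of nontrivial representations of the components, so there are at most $\log_2d$ components. By the classification of finite simple groups and the degree bounds of [LS], each of them has order $\exp O(\log^2d)$, unless it is a cover of an alternating group $\Alt(m)$.

Suppose that no such $m$ exceeds $d^{3/4}$. Then the generalized Fitting subgroup $P^*$ has order $\exp O(d^{3/4}\log^2d)$. It is generated by $O(\log d)$ elements, since quasisimple groups have two generators. As $P^*$ contains its centralizer, $|P|\leqslant|P^*|^{O(\log d)}=e^{o(d)}$. In this case any basis will do.

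Suppose next that some $m$ exceeds $d^{3/4}$. For large $m$, the only nontrivial irreducible representation of a perfect central extension of $\Alt(m)$ of degree less than $m^{4/3}$ is the standard one, $S$, of degree $m-1$ ([Ra], [Sc]). So this component is $\Alt(m)$. There is no room for a second component of this size, so it is normal in $P$. Hence $U=S\otimes W$ with $\dim W\leqslant2d^{1/4}$. The centralizer of $\Alt(m)$ in $P$ embeds in ${\rm GL}(W)$, so $\Alt(m-1)$ has index at most $2m\cdot3^{4\sqrt d}$ in $P$. It permutes a basis of $U$, and the claim is proved.

Choose $d_0$ so that the orbit in the claim has at most $e^{\varepsilon d}$ elements when $d>d_0$. Choose such an orbit of bases, $F$-equivariantly, in every summand of dimension greater than $d_0$. Then $F$ acts on the product of these orbits, which has at most $e^{\varepsilon N}$ elements. Let $F_1$ be the stabilizer of one element. It permutes a decomposition of $E$ into subspaces of dimension at most $d_0$. Pick a basis in one summand from each $F_1$-orbit, and let $\Omega$ be the union of the $F_1$-orbits of these vectors. By 2.1 we may take $C=d_03^{d_0^2}$. \hfill$\square$

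\para{4.3.} We will use two lower bounds for $\eta(F)$.

(i) Suppose that a chain of $\ell+1$ subgroups of $F$ has pairwise distinct fixed spaces. Adjoining elements one at a time gives a flag as in 3.1 with at least $\ell$ steps. At least half of these steps have $u_i\leqslant2N/\ell$. Hence $\eta(F)\geqslant\frac\ell2\log\frac\ell2$.

(ii) Suppose that some elements of rank at most $\sqrt N$ have a common fixed space of codimension $s$. They give a flag with all $u_i\leqslant\sqrt N$. Hence $\eta(F)\geqslant\frac s2\log N$.

\para{4.4.} {\it Proof of Proposition 4.1.} Assume that $|F|>e^{\varepsilon N}$ and that $N$ is large. Take $F_1$, $\Omega$ and $C$ from Lemma 4.2, applied with $\varepsilon/4$. Then $F_1$ acts faithfully on $\Omega$, and $|\Omega|\leqslant CN$. The rank of an element of $F_1$ is at most the number of points of $\Omega$ which it moves. Put $L=(\log N)^2$.

In each $F_1$-orbit in $\Omega$, choose an invariant partition into parts of size at most $L$ which is as coarse as possible. Call these parts {\it cells}. If the orbit has more than one cell, choose also a minimal strictly coarser invariant partition, and call its parts {\it clusters}. A cluster has more than $L$ points, and its stabilizer acts primitively on its cells. Call a cluster {\it exceptional} if it has $m>L$ cells and this primitive group does not contain $\Alt(m)$. The primitive group then has order less than $50m^{\sqrt m}$, by [Ma, Corollary 1.1].

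Let $F_2$ consist of the elements of $F_1$ which preserve every cluster, permute the cells of each cluster evenly, and preserve every cell of every exceptional cluster. It is normal in $F_1$. There are at most $CN/L$ clusters, so $[F_1:F_2]=e^{o(N)}$. Consequently $|F_2|\geqslant|F|^{1/2}$.

On the cells of a cluster with $m>L$ cells, $F_2$ induces either the trivial group or $\Alt(m)$. In the latter case call the cluster {\it active}. Let $D$ be the kernel of the action of $F_2$ on the set of cells of active clusters. The orbits of $D$ in $\Omega$ have at most $L^2$ points.

\vskip1mm
{\it Case 1: $|D|\geqslant|F|^{1/4}$.} Starting from $D$, pass repeatedly to the stabilizer of a point of $\Omega$ which is not yet fixed. Each step has index at most $L^2$ and enlarges the fixed space. The number of steps is therefore
$$\ell\geqslant\frac{\log|F|}{16\log\log N}\geqslant2\sqrt N.$$
By 4.3(i), $\eta(F)\geqslant\frac\ell4\log N\geqslant B\log|F|$, so (b) holds.

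\vskip1mm
From now on we may assume that $|F_2/D|\geqslant|F|^{1/4}$. The group $F_2/D$ is a subdirect product of nonabelian simple groups. It is therefore a direct product $\prod_i\Alt(m_i)$, with $m_i>L$, and exactly one factor acts nontrivially on the cells of any given active cluster. As $m_i>6$, every automorphism of $\Alt(m_i)$ is induced by a permutation. So in each cluster on which the $i$-th factor acts, we can label the cells by $1,\ldots,m_i$ in such a way that the action is the natural one. Let $w_i$ be the total number of points with a given label in these clusters. For $T\subset\{1,\ldots,m_i\}$, let $\Omega_{i,T}$ be the set of the $w_i|T|$ points with labels in $T$. We claim:

\vskip1mm
\noindent$(*)$ {\it If $|T|>L$, some subgroup $K_{i,T}$ of $F_2$ moves only points of $\Omega_{i,T}$ and maps onto the subgroup $\Alt(T)$ of the $i$-th factor.}
\vskip1mm

Indeed, let $H$ be the inverse image of $\Alt(T)$ in $F_2$. It preserves each cell outside $\Omega_{i,T}$, except that it may permute the cells within a cluster having at most $L$ cells. So every composition factor of the group induced by $H$ on $\Omega-\Omega_{i,T}$ has order at most $\lfloor L\rfloor!<|\Alt(T)|$. The kernel $K_{i,T}$ of this action must then have nontrivial image in $\Alt(T)$. The image is normal, so it is all of $\Alt(T)$.

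Put $w=\lceil40BC\rceil$.

\vskip1mm
{\it Case 2: $w_i\geqslant w$ for every $i$.} We have $\sum m_i\log m_i\geqslant\frac14\log|F|$ and $\sum m_iw_i\leqslant CN$. The factors with $w_i>L$ thus contribute $o(N)$ to the first sum. Writing $\sum'$ for a sum over the other factors, we obtain
$${\sum}'m_i\geqslant\frac{\log|F|}{10\log N}.$$
For these factors, take all the groups $K_{i,T}$ with $|T|=\lfloor L\rfloor+1$. Their elements have rank at most $2L^2\leqslant\sqrt N$. The group $K$ which they generate moves at least $w\sum'm_i$ points of $\Omega$, and these points lie in at least $(w/C)\sum'm_i$ of the summands $U_b$.

A $K$-orbit of $k\geqslant2$ summands contributes at least $k-1$ to the codimension of $E^K$. A $K$-stable summand containing a moved point contributes at least $1$. So this codimension is at least $(w/2C)\sum'm_i$. By 4.3(ii), $\eta(F)\geqslant(w/40C)\log|F|$, and (b) holds.

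\vskip1mm
{\it Case 3: $w_i<w$ for some $i$.} Let $p$ be the least prime greater than $2\,w!+1$. It depends only on $\varepsilon$ and $B$, so we may assume that $p<L$. Choose a set $T$ of $p$ labels. Inside $K_{i,\{1,\ldots,m_i\}}$, take the inverse image of $\Alt(T)$. Its orbits outside $\Omega_{i,T}$ have at most $w_i$ points. The argument for $(*)$ now gives a subgroup $H$ which moves only points of $\Omega_{i,T}$ and maps onto $\Alt(T)$.

The kernel of $H\to\Alt(T)$ has orbits of size less than $p$, so its order is prime to $p$. A Sylow $p$-subgroup $\langle h\rangle$ of $H$ thus has order $p$, and it has exactly $w_i$ orbits in $\Omega_{i,T}$. By the Frattini argument, its normalizer maps onto the normalizer of its image in $\Alt(T)$. So some $k\in H$ induces an automorphism of $\langle h\rangle$ of order $(p-1)/2$. Replacing $k$ by $k^p$, we may assume that its order is prime to $p$.

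Put $a=k^{w!}$. As $(p-1)/2>w!$, the element $a$ does not centralize $h$. It preserves every $\langle h\rangle$-orbit in $\Omega$. Since $\Omega$ spans $E$, this gives $\im(a-1)\subset\im(h-1)$. So (c) holds with $r=pw$. \hfill$\square$

\sect{5. Elliptic elements of bounded rank}

We return to the notation of 2.3. An element of the point group need not come from an element of finite order in $\Gamma_\infty$. The element $a$ in 4.1(c) serves to remove this difficulty.

\para{5.1. Lemma.} {\it If the point group $F$ satisfies {\rm 4.1(c)}, then $\Gamma_\infty$ contains an element of order $p$ whose image in $F$ generates $\langle h\rangle$.}

\pf Any lifts of $a$ and $h$ to $\overline\Gamma_\infty$ act on $\bR^N/\im(h-1)$ by translations. Their commutator acts trivially on this quotient, and its linear part generates $\langle h\rangle$. So the commutator has a fixed point, and has order $p$.

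Consider the set of $\Lambda$-conjugacy classes of subgroups of order $p$ in $\overline\Gamma_\infty$ which map onto $\langle h\rangle$. We have shown that it is nonempty. It is thus a principal homogeneous space under the finite $p$-group $H^1(\langle h\rangle,\Lambda)$. The element $a$ acts affinely on it and has order prime to $p$, so it has a fixed point. We can therefore choose the lifts $\bar h$ and $\bar a$ so that $\bar h$ has order $p$ and $\bar a$ normalizes $\langle\bar h\rangle$.

Lift them further to $\tilde h,\tilde a\in\Gamma_\infty$. The inverse image of $\langle\bar h\rangle$ is abelian, and $\tilde h^p$ is central in $\Gamma_\infty$. Hence $g=[\tilde a,\tilde h]$ satisfies $g^p=[\tilde a,\tilde h^p]=1$. Its image $[a,h]$ generates $\langle h\rangle$. \hfill$\square$

\para{5.2. Proposition.} {\it Given $r$, there is $\delta>0$ such that the following holds for all sufficiently large $n$. Suppose that $\Gamma_\infty$ contains an element $g\neq1$ of finite order whose image in $F$ has rank at most $r$. Then there are an integer $u$, with $1\leqslant u\leqslant r$, and a noncocompact lattice $\Gamma'$ in $G_{n-u}$ such that $\nu(\Gamma)\geqslant e^{\delta n}\nu(\Gamma')$.}
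\vskip1mm

The proof occupies 5.3--5.6. All constants in it, including those implicit in $o(1)$, depend only on $r$.

\para{5.3.} The element $g$ is a rotation about a subspace through $\infty$. We identify it with its lift to $U(V)$ which acts trivially on that subspace. This lift has rank $u$, with $1\leqslant u\leqslant r$. Put $V_Y=\ker(g-1)$, let $Y\subset X$ be the corresponding subspace, and let $m=\dim_\bR Y$.

Let $\Delta$ be the stabilizer of $Y$ in $\Gamma$, and $S$ the kernel of its action on $Y$. The group $S$ embeds in $F$ and acts faithfully on a sublattice of $\Lambda$ of rank at most $r$. So $|S|\leqslant3^{r^2}$.

The group $\Gamma'=\Delta/S$ is a noncocompact lattice in $G_{n-u}$. To see this, let $M$ be the quotient of $X$ by a torsion-free normal subgroup of finite index in $\Gamma$. Then $Y$ covers a component of the fixed set of $g$ in $M$. This component is closed, and its intersection with each cusp of $M$ is a cone over a compact set, so it has finite volume. It is noncompact, since it contains a ray going to the cusp $\infty$.

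Let $\cR$ be the set of elements $\gamma\neq1$ of $U(V)$ which have rank at most $2r$ and map into $\Gamma$. Assume that $n\geqslant8r$. Then distinct elements of rank at most $4r$ have distinct images in $G_n$. So bounded subsets of $\cR$ are finite, and any two elements of $\cR$ generate a discrete group. For $y\in Y$, put
$$\psi(y)=\min_{\gamma\in\cR}\|\gamma-1\|_y>0.$$
This function is $\Delta$-invariant, and $\log\psi$ is $2$-Lipschitz.

We will apply Lemma 2.4 with two kinds of indices. The first are the parabolic fixed points $\xi$ of $\Gamma$. The stabilizer of $\xi$ in $\Delta$ preserves the projection of the line $\xi$ to $V_Y$, which is nonzero because $V_Y^\perp$ is positive definite. The second are the $\gamma\in\cR$ which are not the identity on $V_Y$, with $\Delta$ acting by conjugation. The stabilizer of $\gamma$ preserves the projection of $\im(\gamma-1)$ to $V_Y$, which is nonzero and proper.

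The {\it proportion} of an invariant subset of $Y$ will mean its volume in $\Delta\backslash Y$ divided by $\vol(\Delta\backslash Y)$.

\para{5.4. Lemma.} {\it There is a constant $\rho>0$ such that $\{y\in Y\,|\,\psi(y)<\rho\}$ has proportion $o(1)$ as $n\to\infty$.}

\pf By the theorem of Zassenhaus and Kazhdan-Margulis ([R, Theorem 8.16]), a Lie group has a neighborhood of the identity whose intersection with any discrete subgroup lies in a connected nilpotent subgroup. In view of 2.2, there is thus a constant $\rho_0\leqslant1/2$ with the following property. Any two elements of $\cR$ within $\rho_0$ of $1$, in a norm $\|\cdot\|_y$, lie in a connected nilpotent subgroup of $U(V)$. If both are parabolic, they then have the same fixed point. If both are semisimple, they commute, because semisimple elements of a connected nilpotent algebraic group are central.

As $|S|$ is bounded, we may shrink $\rho_0$ so that no element of $\cR$ which is the identity on $V_Y$ is within $\rho_0$ of $1$. Fix an integer $j_0$ with $e^{2-j_0}\leqslant\rho_0$, and put $\rho=e^{-j_0}$.

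We first treat parabolic elements. Let $A_\xi$ be the set of $y\in Y$ such that $\|\gamma-1\|_y<\rho$ for some parabolic $\gamma\in\cR$ fixing $\xi$. Define $A'_\xi$ in the same way with $\rho_0$ in place of $\rho$. The sets $A'_\xi$ are pairwise disjoint. By Lemma 2.4 with $t=1$, the union of the $A_\xi$ has proportion at most $(\cosh1)^{1-m}$.

All other elements of $\cR$ are semisimple. Fix $j\geqslant j_0$. For semisimple $\gamma\in\cR$, put
\begin{align*}
A_\gamma&=\{y\in Y\ |\ \|\gamma-1\|_y<e^{-j},\ \psi(y)\geqslant e^{-j-1}\},\\
A'_\gamma&=\{y\in Y\ |\ \|\gamma-1\|_y<e^{2-j},\ \psi(y)\geqslant e^{-j-3}\}.
\end{align*}
For a given $y$, the elements $\gamma$ with $y\in A'_\gamma$ commute with each other. They are therefore diagonal in one basis of $V\otimes_\bK\bC$, and each fixes all but at most $2r$ vectors of this basis.

Consider those which fix all the basis vectors outside a given set of $2r$. They lie in an affine space of real dimension $4r$, within distance $e^{2-j}$ of $1$. For two distinct ones, $\gamma^{-1}\gamma'$ belongs to $\cR$, so $\|\gamma-\gamma'\|_y\geqslant e^{-j-3}/2$. By comparing volumes of balls, we see that their number is bounded by a constant $C_1$. Hence $y$ lies in at most $C_1(n+1)^{2r}$ of the sets $A'_\gamma$.

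Moreover, $y$ lies in none of them unless $e^{-j-3}\leqslant\psi(y)<e^{2-j}$, and this happens for at most five values of $j$. Apply Lemma 2.4 with $t=1$ and sum over $j$. Together with the parabolic estimate, this shows that $\{\psi<\rho\}$ has proportion at most
$$\big(1+5C_1(n+1)^{2r}\big)(\cosh1)^{1-m}=o(1).\eqno\square$$

\para{5.5. Lemma.} {\it There is a constant $t>0$ such that the set of points of $Y$ within distance $t$ of a translate $\gamma Y\neq Y$, $\gamma\in\Gamma$, has proportion $o(1)$.}

\pf Let $\cC\subset\cR$ be the $\Gamma$-conjugacy class of $g$. For $\gamma\in\cC$, let $Y_\gamma$ be its fixed set in $X$. These sets are the translates of $Y$.

Let $W$ be a subspace of signature $(2r,1)$ containing the line $y$. The elements of $U(W)$ which move $y$ by at most $1$ form a compact set. Cover it by $J$ subsets, in each of which any two elements $\alpha,\beta$ satisfy $\|\alpha^{-1}\beta-1\|_y<\rho/2$. The number $J$ can be taken to depend only on $r$. Put $t=1/(4J)$.

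Suppose that $y\in Y$ and $\psi(y)\geqslant\rho/2$. We claim that the set
$$\cC_y=\{\gamma\in\cC\ |\ d(y,Y_\gamma)\leqslant2t\}$$
has at most $n^{C_2}$ elements, for a constant $C_2$.

Let $\gamma,\gamma'\in\cC_y$. By 2.2, the group which they generate lies in some $U(W)$ as above, and its nontrivial elements belong to $\cR$. A word of length at most $J$ in $\gamma^{\pm1},\gamma'^{\pm1}$ moves $y$ by at most $4tJ=1$. Since $\psi(y)\geqslant\rho/2$, these words represent at most $J$ different elements. So the whole group has order at most $J$.

It follows that for $\gamma\neq\gamma'$, the number $\tr(\gamma^{-1}\gamma'-1)$ lies in a finite set $\Sigma$ of nonzero numbers which depends only on $r$. We now use the polynomial argument for sets with few distances (cf.\ [DGS]). The polynomial
$$f_\gamma(x)=\prod_{\sigma\in\Sigma}\big(\tr(\gamma^{-1}x-1)-\sigma\big),\qquad x\in{\rm End}(V),$$
vanishes at every element of $\cC_y$ except $\gamma$. So the $f_\gamma$, $\gamma\in\cC_y$, are linearly independent. They have degree $|\Sigma|$ in $(n+1)^2$ variables, and the claim follows.

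For $\gamma\in\cC$ with $Y_\gamma\neq Y$, put
\begin{align*}
A_\gamma&=\{y\in Y\ |\ d(y,Y_\gamma)\leqslant t,\ \psi(y)\geqslant\rho\},\\
A'_\gamma&=\{y\in Y\ |\ d(y,Y_\gamma)\leqslant2t,\ \psi(y)\geqslant\rho/2\}.
\end{align*}
Lemma 2.4 applies, as $e^{2t}<2$. The union of the $A_\gamma$ thus has proportion at most $n^{C_2}(\cosh t)^{1-m}=o(1)$. Lemma 5.4 accounts for the points with $\psi<\rho$. \hfill$\square$

\para{5.6.} {\it Proof of Proposition 5.2.} Let $Y'$ be the set of points of $Y$ at distance more than $t$ from every other translate of $Y$. For large $n$ its proportion is at least $1/2$. Let $\mathcal T$ be the union of the open normal discs to $Y$ of radius $t/2$ centered at the points of $Y'$. If $\gamma\in\Gamma$ and $\gamma\mathcal T$ meets $\mathcal T$, then $\gamma Y$ passes within $t$ of a point of $Y'$, so $\gamma\in\Delta$. Thus $\Delta\backslash\mathcal T$ embeds in $\Gamma\backslash X$.

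Integrate the density given in the proof of 2.4 over the distances from $Y$ between $t/4$ and $t/2$. As $|S|$ and the codimension of $Y$ are bounded, we get
$$\vol(\Gamma\backslash X)\geqslant C_3\,(\cosh(t/4))^m\vol(\Gamma'\backslash Y)$$
with a constant $C_3>0$. By 2.1, the volume of the compact dual decreases with $n$ once $n$ is large. So the same inequality holds between $\nu(\Gamma)$ and $\nu(\Gamma')$. Since $m\geqslant n-r$, we may take $\delta=\frac12\log\cosh(t/4)$. \hfill$\square$

\sect{6. Proofs of the theorems}

\para{6.1.} {\it Proof of Theorem 1.4.} Put $f(n)=2^{0.192n}$ if $\bK=\bR$, and $f(n)=n^{0.95n}$ if $\bK=\bC$. Let $n$ be large, and let $\Gamma$ be a noncocompact lattice in $G_n$. We apply Proposition 4.1 to the point group $F$ of a cusp, with $\varepsilon=10^{-3}$ and $B=10^4$.

Suppose first that (a) or (b) holds. We check that $\nu(\Gamma)\geqslant f(n)$. If $\bK=\bR$ and (a) holds, this follows from the first bound in (1). If $\bK=\bR$ and (a) fails, then (b) holds, and the second bound gives
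$$\nu(\Gamma)\geqslant9^{-N}|F|^{B/2-1}\geqslant(e^4/9)^N\geqslant f(n).$$
If $\bK=\bC$, then $\log|F|\leqslant\max(\varepsilon N,\,B^{-1}N\log N)$ with $N<2n$. The inequality then follows from (2) and Stirling's formula.

Suppose now that (c) holds. By Lemma 5.1 and Proposition 5.2, there is a noncocompact lattice $\Gamma'$ in $G_{n-u}$, with $1\leqslant u\leqslant r$, such that
$$\nu(\Gamma)\geqslant e^{\delta n}\nu(\Gamma')\geqslant\frac{f(n)}{f(n-u)}\,\nu(\Gamma').$$
The second inequality holds for large $n$, because $f(n)/f(n-u)$ is bounded by a polynomial in $n$.

Let $c_n$ be the infimum of $\nu(\Gamma)/f(n)$ over the noncocompact lattices in $G_n$. It is positive, since the covolumes of lattices in a fixed simple Lie group are bounded below, by the Kazhdan-Margulis theorem ([R, Chapter XI]). We have shown that
$$c_n\geqslant\min(1,c_{n-1},\ldots,c_{n-r})$$
for all large $n$. Hence $\inf_nc_n>0$, and the theorem follows. \hfill$\square$

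\para{6.2.} {\it Proof of Theorem 1.2.} Suppose that $G$ is not locally isomorphic to any ${\rm PO}(n,1)$ or ${\rm PU}(n,1)$. Then every lattice in $G$ is arithmetic, by Margulis [M], Corlette [C], and Gromov and Schoen [GS]. By [BP, \S7], only finitely many such $G$ contain an arithmetic lattice with $0<|\chi|\leqslant c$.

For the two remaining families, $\chi(\Gamma)\neq0$ implies that $|\chi(\Gamma)|\geqslant\nu(\Gamma)$, so Theorem 1.4 bounds $n$. Thus only finitely many groups $G$ occur.

The group ${\rm PSL}_2(\bC)$ is not among them, since its lattices have $\chi=0$. By Wang's theorem [W], a simple Lie group other than ${\rm PSL}_2(\bR)$ and ${\rm PSL}_2(\bC)$ has only finitely many conjugacy classes of lattices of bounded covolume. This completes the proof. \hfill$\square$

\sect{References}

\rf{Ad} Adams, C., {\it The noncompact hyperbolic $3$-manifold of minimal volume.} Proc. Amer. Math. Soc. {\bf 100}(1987).

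\rf{AW} Adeboye, I., Wei, G., {\it On volumes of hyperbolic orbifolds.} Algebr. Geom. Topol. {\bf 12}(2012).

\rf{As} Aschbacher, M., {\it Finite group theory.} Cambridge Univ. Press (1986).

\rf{Ba} Babai, L., {\it Graph isomorphism in quasipolynomial time.} arXiv:1512.03547.

\rf{BT} Bakker, B., Tsimerman, J., {\it The Kodaira dimension of complex hyperbolic manifolds with cusps.} Compositio Math. {\bf 154}(2018).

\rf{Be} Belolipetsky, M., {\it On volumes of arithmetic quotients of ${\rm SO}(1,n)$.} Ann. Sc. Norm. Super. Pisa (5) {\bf 3}(2004).

\rf{BE} Belolipetsky, M., Emery, V., {\it On volumes of arithmetic quotients of ${\rm PO}(n,1)^\circ$, $n$ odd.} Proc. London Math. Soc. {\bf 105}(2012).

\rf{BP} Borel, A., Prasad, G., {\it Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups.} Publ. Math. IHES {\bf 69}(1989).

\rf{CZ} Cohn, H., Zhao, Y., {\it Sphere packing bounds via spherical codes.} Duke Math. J. {\bf 163}(2014).

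\rf{Co} Collins, M. J., {\it On Jordan's theorem for complex linear groups.} J. Group Theory {\bf 10}(2007).

\rf{C} Corlette, K., {\it Archimedean superrigidity and hyperbolic geometry.} Ann. of Math. {\bf 135}(1992).

\rf{DGS} Delsarte, P., Goethals, J. M., Seidel, J. J., {\it Spherical codes and designs.} Geom. Dedicata {\bf 6}(1977).

\rf{ES} Emery, V., Stover, M., {\it Covolumes of nonuniform lattices in ${\rm PU}(n,1)$.} Amer. J. Math. {\bf 136}(2014).

\rf{GR} Garland, H., Raghunathan, M. S., {\it Fundamental domains for lattices in $(\bR$-$)$rank $1$ semisimple Lie groups.} Ann. of Math. {\bf 92}(1970).

\rf{GP} Gromov, M., Piatetski-Shapiro, I., {\it Non-arithmetic groups in Lobachevsky spaces.} Publ. Math. IHES {\bf 66}(1988).

\rf{GS} Gromov, M., Schoen, R., {\it Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one.} Publ. Math. IHES {\bf 76}(1992).

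\rf{HP} Hersonsky, S., Paulin, F., {\it On the volumes of complex hyperbolic manifolds.} Duke Math. J. {\bf 84}(1996).

\rf{H} Hild, T., {\it The cusped hyperbolic orbifolds of minimal volume in dimensions less than ten.} J. Algebra {\bf 313}(2007).

\rf{KL} Kabatiansky, G. A., Levenshtein, V. I., {\it Bounds for packings on a sphere and in space.} Problems Inform. Transmission {\bf 14}(1978).

\rf{K} Kellerhals, R., {\it Volumes of cusped hyperbolic manifolds.} Topology {\bf 37}(1998).

\rf{KPS} Kempe, J., Pyber, L., Shalev, A., {\it Permutation groups, minimal degrees and quantum computing.} Groups Geom. Dyn. {\bf 1}(2007).

\rf{LS} Landazuri, V., Seitz, G. M., {\it On the minimal degrees of projective representations of the finite Chevalley groups.} J. Algebra {\bf 32}(1974).

\rf{M} Margulis, G. A., {\it Discrete subgroups of semisimple Lie groups.} Springer-Verlag (1991).

\rf{Ma} Mar\'oti, A., {\it On the orders of primitive groups.} J. Algebra {\bf 258}(2002).

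\rf{Pa} Parker, J. R., {\it On the volumes of cusped, complex hyperbolic manifolds and orbifolds.} Duke Math. J. {\bf 94}(1998).

\rf{P} Prasad, G., {\it Volumes of $S$-arithmetic quotients of semi-simple groups.} Publ. Math. IHES {\bf 69}(1989).

\rf{PY} Prasad, G., Yeung, S.-K., {\it Fake projective planes.} Invent. Math. {\bf 168}(2007); addendum, {\bf 182}(2010).

\rf{R} Raghunathan, M. S., {\it Discrete subgroups of Lie groups.} Springer-Verlag (1972).

\rf{Ra} Rasala, R., {\it On the minimal degrees of characters of $S_n$.} J. Algebra {\bf 45}(1977).

\rf{Sc} Schur, I., {\it \"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen.} J. Reine Angew. Math. {\bf 139}(1911).

\rf{W} Wang, H.-C., {\it Topics on totally discontinuous groups.} In: Symmetric spaces, Dekker (1972).

\rf{We} Weisfeiler, B., {\it Post-classification version of Jordan's theorem on finite linear groups.} Proc. Nat. Acad. Sci. U.S.A. {\bf 81}(1984).

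\end{document}
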